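# Simplex bounds for partial coverings of hyperbolic and spherical three-space by congruent balls

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study arrangements of congruent balls that need be neither packings nor coverings. We show that the fraction of space covered by such an arrangement is at most the fraction of a regular tetrahedron covered, at the same density, by balls centred at its vertices. The bound holds in all closed hyperbolic three-manifolds, for all radii and densities. It also holds for horoballs in cusped manifolds, where it is attained at every density, and for $N\ge120$ balls in the three-sphere. This extends Fejes Tóth's theorem on sums of moments to these spaces. The proof combines three integrations by parts between the Voronoi and Delaunay complexes with explicit test functions. No assumption is made on the shape of the Delaunay cells.

## 1. Introduction

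We are concerned with arrangements $\mathcal B$ of possibly overlapping balls in a three-dimensional space $M$ of constant curvature $K=\pm1$, in the following three situations.

- **(H)** $M=\mathbb H^3/\Gamma$ is a closed hyperbolic manifold, and $\mathcal B$ consists of the projections of $N$ balls of radius $r$.
- **(C)** $M=\mathbb H^3/\Gamma$ is a noncompact hyperbolic manifold of finite volume, and $\mathcal B$ consists of the projections of horoballs, one for each cusp.
- **(S)** $M=\mathbb S^3$, and $\mathcal B$ consists of $N$ balls of radius $r$.

Let $V$ be the total volume of the balls, counted with multiplicity. In case (C), each horoball is taken modulo its stabilizer. Let $U\subset M$ be the uncovered set, and put
$$\operatorname{dens}(\mathcal B)=V/|M|,\qquad \operatorname{cov}(\mathcal B)=1-|U|/|M|.$$

The comparison object is a regular tetrahedron $T$ of the same geometry, with balls of radius $r$ at its vertices. In case (C), $T$ is ideal and carries four symmetrically placed horoballs. We define $\operatorname{dens}(T)$ and $\operatorname{cov}(T)$ by the same formulas, counting in $V$ the part of each ball that lies in the solid angle of $T$ at its centre. The *simplex bound* is the assertion
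$$\operatorname{dens}(\mathcal B)\le\operatorname{dens}(T)\quad\Longrightarrow\quad\operatorname{cov}(\mathcal B)\le\operatorname{cov}(T).\tag{1.1}$$

In dimension two, the corresponding statement is a form of L. Fejes Tóth's theorem on sums of moments [12]. The expectation that the regular simplex plays the same role in higher dimensions goes back to Coxeter [7] and Fejes Tóth [11, 12].

Two extreme cases of (1.1) are classical problems. The first is the simplex bound for packings. It was proved by Rogers [15] in Euclidean space, by Böröczky and Florian [5] in $\mathbb H^3$, and by Böröczky [4] in all spaces of constant curvature. For horoballs it gives the density $0.853\ldots$ that is used in volume estimates for cusped manifolds. The second is the simplex bound for coverings, proved in Euclidean space by Coxeter, Few and Rogers [8]. Coverings of $\mathbb S^3$ are the subject of the recent preprint [2], which we know only through its citation in [16].

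The literature on the range between these extremes is mostly Euclidean. Bezdek and Lángi [3] prove the analogue of (1.1) in every dimension, assuming that the mutual distances of the centres are at least the edge length of $T$. Edelsbrunner and Iglesias-Ham [9] and Luo [13] obtain optimality results among lattices. Conway and Sloane [6] conjectured the simplex bound for the second moment. We know of no proof of (1.1) at intermediate densities in a curved three-dimensional space.

Our purpose is to prove (1.1) without restriction in cases (H) and (C), and for all $N\ge120$ in case (S). Smaller values of $N$ on the sphere are not covered.

The difficulty is that, with no separation or covering hypothesis, a Delaunay cell may be arbitrarily degenerate and need not contain its circumcentre. The decomposition of space into orthoschemes then has negative weights. We use these weights only through linear identities and one inequality for triangles. All other inequalities are integrated against positive measures on the Voronoi faces.

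Section 2 fixes the normalization, and Section 3 contains the duality formulas. These reduce the problem to three pointwise inequalities for a pair of test functions. In Section 4 we choose a cost function for which $T$ is stationary, and in Section 5 we estimate its averages. The test functions are constructed in Section 6. The main result, Theorem 7.1, is stated and proved in Section 7, and Section 8 discusses its scope. The numerical estimates on one kernel are collected in Appendix A.

## 2. Notation and normalization

- We equip $\mathbb R^4$ with the Euclidean product if $K=1$ and with the Lorentz product if $K=-1$. The model space is $\{\langle x,x\rangle=K\}$, taking the upper sheet if $K=-1$.
- A ball is represented by its centre $p$. A horoball is written as $\{-\langle x,p\rangle\le1\}$ with $p$ a future null vector. We call the vectors $p$ *sites*. The sites of the lift of $\mathcal B$ form a $\Gamma$-invariant set $X$, with $\Gamma$ trivial in case (S).
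- The number $\ell>0$ is defined by $\langle p_i-p_j,p_i-p_j\rangle=4\ell^2$ for distinct sites $p_i,p_j$ of $T$. In case (S) we assume throughout that $T$ has edge length at most $\pi/5$, so that $\ell\le\sin(\pi/10)$.
- For a point $x$, let $p$ be a nearest site, that is, one maximizing $\langle x,p\rangle$. Set
$$c=K\langle x,p\rangle,\qquad s=\ell^{-2}\big(\langle p,p\rangle-K\langle x,p\rangle^2\big).$$
For example, in case (H), $c=\cosh d$ and $\ell^2s=\sinh^2d$, where $d=\operatorname{dist}(x,p)$.

In $T$, the function $s$ equals $1$ at the midpoints of the edges, $4/3$ at the centres of the faces, and $3/2$ at the centre. If the balls of $T$ do not overlap, or if they cover $T$, then (1.1) is obvious. We may therefore assume that the balls of both $T$ and $\mathcal B$ are given by
$$s\le h,\qquad\text{where }1<h<3/2.$$

Let $c_*$ be the value of $c$ at $s=3/2$. Wherever $c>0$ we have $c=c_*/\omega(s)$, with
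$$\omega(s)=\big(1-\theta(\tfrac32-s)\big)^{-1/2},\qquad\theta=-K\ell^2/c_*^2\in[-0.112,\tfrac23].$$
Case (C) corresponds to $\theta=2/3$. The variable $s$ always ranges over the positive numbers at which $\omega$ is defined. Put
$$\eta(s)=-s\omega'/\omega=\tfrac12\theta s\omega^2,\qquad W(s)=\int_0^s\sqrt S\,\omega(S)\,dS.$$
Then
$$\eta\le\tfrac12,\qquad s\eta'=\eta(1-2\eta),\qquad\omega''=3\eta^2\omega/s^2,\qquad sW''=(\tfrac12-\eta)W'\ge0.\tag{2.1}$$
If $\theta<0$, then $-0.056\,s\le\eta<0$ on $(0,3/2]$. In all cases $|s\eta'|\le1/8$ on $(0,3/2]$. On the interval $I=[4/3,3/2]$ we have $\max\omega\le1.061\min\omega$.

## 3. Discrete calculus on the Voronoi and Delaunay complexes

### 3.1. The two complexes

In case (S), we assume in this section that $X$ lies in no closed hemisphere. Then $c>0$ everywhere in all three cases. The Voronoi complex of $X$ has finitely many faces modulo $\Gamma$, and those of dimension at most two are compact. For case (C), see Epstein and Penner [10].

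- A *Delaunay cell* $\sigma$ is the convex hull in $\mathbb R^4$ of the sites nearest to some point. If $\dim\sigma=k$, the dual Voronoi face $\sigma^*$ has dimension $3-k$.
- The direction space of $\sigma$ is orthogonal to the points of $\sigma^*$. Hence $\sigma$ is a Euclidean polytope, of $k$-volume $|\sigma|$. It is inscribed in a sphere whose centre $o_\sigma$ is the orthogonal projection of $0$ on its affine hull. We denote the radius by $\ell R_\sigma$.
- For a facet $\sigma$ of $\tau$, let $H(\sigma,\tau)$ be the signed distance from $o_\tau$ to the affine hull of $\sigma$, positive on the side of $\tau$. Set
$$\lambda(\sigma,\tau)=\frac{|\sigma|\,H(\sigma,\tau)}{\dim\tau\cdot|\tau|},\qquad\text{so that}\qquad\sum_\sigma\lambda(\sigma,\tau)=1.$$
- For a function $\gamma(\sigma,s)$, set
$$\mathcal I_k[\gamma]=\binom3k^{-1}\sum_{\dim\sigma=k}|\sigma|\int_{\sigma^*}\gamma(\sigma,s(x))\,dx,$$
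where the sum is taken modulo $\Gamma$.

Summation by parts between orthogonal primal and dual meshes, with these signed circumcentric weights, is a technique of finite volume analysis; see Andreianov, Bendahmane and Karlsen [1, Sections 3–4 and Appendix B].

### 3.2. Duality formulas

**Proposition 3.1.** *Let $k\in\{1,2\}$ and let $\gamma$ be locally Lipschitz in $s$. Then $s\ge R_\sigma^2$ on $\sigma^*$, with equality if $\dim\sigma=3$, and*
$$\mathcal I_k\Big[c\Big(\gamma+\frac{2(s-R_\sigma^2)}{3-k}\partial_s\gamma\Big)\Big]=\mathcal I_{k+1}\Big[\sum_\sigma\lambda(\sigma,\tau)\gamma(\sigma,s)\Big].\tag{3.1}$$

*Proof.* On $\sigma^*$ we have $\langle x,p\rangle=\langle x,o_\sigma\rangle$ for every vertex $p$ of $\sigma$. The field $Y=cx-o_\sigma$ is tangent to $\sigma^*$, and along $\sigma^*$
$$\operatorname{div}Y=(3-k)c,\qquad|Y|^2=\ell^2(s-R_\sigma^2),\qquad\nabla s=2c\,Y/\ell^2.$$
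The outer normal of $\sigma^*$ along its facet $\tau^*$ is the unit vector $\nu$ parallel to $\tau$, orthogonal to $\sigma$ and pointing into $\tau$. Thus
$$\langle Y,\nu\rangle=\langle o_\tau-o_\sigma,\nu\rangle=H(\sigma,\tau).$$
Apply the divergence theorem to $\gamma Y$, multiply by $|\sigma|$, and sum. ∎

For constants $a,b$ to be chosen later, define the *cost function* $f$ by
$$\Lambda(s)=aW(h)-bW(s)+\big(W(s)-W(h)\big)_+,\qquad f(s)=\omega(s)s^{-3/2}\Lambda(s).$$

**Proposition 3.2.** *We have*
$$2c_*\big(|U|+aV-b|M|\big)=3\,\mathcal I_1[f/\omega].\tag{3.2}$$

*Proof.* On the Voronoi cell of $p$, take $Y=cx-p$. The field $\Lambda(s)s^{-3/2}Y$ has divergence $2c_*(\mathbf 1_{s>h}-b)$. Since $H(p,e)=|e|/2$ for every edge $e$, its total outward flux through the Voronoi facets is $3\mathcal I_1[f/\omega]$.

The spheres or horospheres of level $s$ about the sites have total area $A_0s$, for a constant $A_0$. The coarea formula gives $V=A_0\ell W(h)/(2c_*)$. The flux through them is $A_0\ell\Lambda(s)$, which tends to $2c_*aV$ as $s\to0$. The divergence theorem gives (3.2). ∎

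**Remark 3.3.** Both formulas also hold for $T$ and its four sites, with the Voronoi faces intersected with $T$. Indeed, the fields $Y$ have no flux through $\partial T$.

### 3.3. Inequalities for the signed weights

For an edge, put $v(e)=R_e^2$. For a Delaunay polygon $\sigma$, let $v(\sigma)$ be the mean over $\sigma$ of
$$q(y)=R_\sigma^2-|y-o_\sigma|^2/\ell^2=\big(\langle p,p\rangle-\langle y,y\rangle\big)/\ell^2.$$
This is the integrand of Rajan's functional [14]. In barycentric coordinates on a simplex, $\ell^2q=\sum_{i<j}t_it_j|p_i-p_j|^2$. Hence, for a triangle, $v$ is the mean of the values $v_1,v_2,v_3$ on its edges. We write $\lambda_i$ for the corresponding weights and $R$ for $R_\sigma$.

**Lemma 3.4.** *(i) Every triangle satisfies $v\le\frac34R^2$ and $\sum\lambda_iv_i=3v-\frac32R^2$.*

*(ii) Let $D\ge0$ be nonincreasing. Then $\sum\lambda_iD(v_i)\ge0$. If moreover $v<\frac23R^2$, and $D(x)\ge P(\frac78-\frac43x)$ for some $P\ge0$ and all $x$, then $\sum\lambda_iD(v_i)\ge P(\frac78-v)$.*

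*(iii) Every three-dimensional Delaunay cell satisfies $\sum_\sigma\lambda(\sigma,\tau)v(\sigma)\le\frac23R_\tau^2$.*

*Proof.* (i) For $k+1$ points on a sphere of radius $\ell R$, the squared mutual distances sum to at most $(k+1)^2\ell^2R^2$, as in [8]. This gives the first claim. The $\lambda_i$ are the barycentric coordinates of the circumcentre, so $\sum_i\lambda_i\sum_j|p_i-p_j|^2=6\ell^2R^2$. This is the second claim.

(ii) Order the angles as $A_1\le A_2\le A_3$. Then $v_i=R^2\sin^2A_i$ and $\lambda_i=\cos A_i/(2\sin A_j\sin A_k)$. If the triangle is not obtuse, all weights are nonnegative and $v\ge\frac23R^2$.

If it is obtuse, then $\lambda_3<0$, and $\lambda_1\ge\frac12$ because $\cos A_1\ge\sin A_2$. Therefore
$$\sum\lambda_iD(v_i)\ge\lambda_1D(v_1)+(1-\lambda_1)D(v_2)\ge\tfrac12\big(D(v_1)+D(v_2)\big).$$
Finally, $v_1+v_2<v_3$ implies $v_1+v_2<\frac32v$.

(iii) By the divergence theorem for $q(y)(y-o_\tau)$, the sum equals $\frac53\bar q-\frac23R_\tau^2$, where $\bar q$ is the mean of $q$ over $\tau$. Triangulate $\tau$ using its vertices. On each tetrahedron, the mean of $q$ is $\sum_{i<j}|p_i-p_j|^2/(20\ell^2)\le\frac45R_\tau^2$. ∎

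**Proposition 3.5.** *Let $\gamma_1(v,s)$ and $\gamma_2(v,s)$ be locally Lipschitz in $s$, with $\gamma_2$ affine and nonincreasing in $v$. Suppose that*
$$\gamma_1+(s-v)\partial_s\gamma_1\le f(s)\qquad\text{for }0<v\le s,\tag{T1}$$
$$\gamma_2(v,s)+2(s-R^2)\partial_s\gamma_2(v,s)\le\omega(s)\sum_i\lambda_i\gamma_1(v_i,s)\qquad\text{for all triangles with }R^2\le s,\tag{T2}$$
$$\gamma_2(\tfrac23s,s)\ge0.\tag{T3}$$
*Finitely many exceptional values of $s$ are allowed in (T1) and (T2). Then $|U|+aV\ge b|M|$.*

*Proof.* Inequality (T2) extends to Delaunay polygons by averaging over a triangulation with area weights. The left side is affine in $v$, and on the right side the contributions of the diagonals cancel.

Now (T1), (T2) and (3.1) give
$$c_*^2\,\mathcal I_1[f/\omega]\ \ge\ c_*\,\mathcal I_2\Big[\sum\lambda\gamma_1\Big]\ \ge\ \mathcal I_3\Big[\sum\lambda\gamma_2\Big].$$
The last term is nonnegative by Lemma 3.4(iii) and (T3). We conclude by (3.2). ∎

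## 4. Choice and properties of the cost function

### 4.1. Averages of the cost

Set
$$G_1(v,s)=\int_0^1f\big(v+u(s-v)\big)\,du,\qquad G_2(v,s)=\int_0^1(\omega G_1)\big(v,\tfrac43v(1-t^2)+t^2s\big)\,dt,$$
where $\omega$ is evaluated at the second argument. These functions solve
$$G_1+(s-v)\partial_sG_1=f,\qquad G_2+2(s-\tfrac43v)\partial_sG_2=\omega G_1.\tag{4.1}$$
We use the notation
$$\Psi_k=G_k(1,\cdot),\quad\psi_k=-\partial_vG_k(1,\cdot),\quad A=\omega\Psi_1,\quad B=\omega\psi_1,\quad g=-f',\quad F=f(1),$$
$$e=s-\tfrac43,\qquad s_t=\tfrac43+t^2e,\qquad x_t=\tfrac43+\tfrac16t^2.$$
Integrals in $u$ and $t$ are over $[0,1]$. In integrals over $u$, functions of $S$ are evaluated at $S=1+u(s-1)$. Thus
$$\psi_1=\int(1-u)g\,du,\qquad\Psi_1'=-\int ug\,du,\qquad\Psi_1=F-(s-1)\psi_1,\tag{4.2}$$
$$\Psi_2=\int A(s_t)\,dt,\qquad\psi_2=\int\big[B(s_t)-\tfrac43(1-t^2)A'(s_t)\big]dt.\tag{4.3}$$
From (4.1) and its derivative in $v$ we get
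$$\begin{aligned}\Psi_1+(s-1)\Psi_1'&=f,&\qquad\psi_1+\Psi_1'+(s-1)\psi_1'&=0,\\ \Psi_2+2e\Psi_2'&=A,&\qquad\psi_2+\tfrac83\Psi_2'+2e\psi_2'&=B.\end{aligned}\tag{4.4}$$
The functions $A'$ and $B'$ are locally Lipschitz. Their derivatives are understood away from $s=h$.

We shall choose $a,b$ so that
$$\Psi_2(\tfrac32)=0,\qquad\psi_2(\tfrac32)=\tfrac32\Psi_2'(\tfrac32).\tag{4.5}$$
By (4.3), the second condition reads $\int[x_tA'(x_t)-B(x_t)]\,dt=0$.

Let $\bar\eta$ be the mean of $\eta(x_t)$ with respect to $\omega(x_t)\,dt$. For $1\le S\le3/2$, put
$$m(S)=\frac1Z\int_{x_t>S}\frac{\omega(x_t)}{x_t-1}\,dt,\qquad\widetilde m(S)=\frac1Z\int_{x_t>S}\frac{\omega(x_t)}{x_t-1}\big[S-(\eta(x_t)-\bar\eta)(x_t-S)\big]dt,$$
where $Z$ is such that $m=1$ on $[1,4/3]$. Under the first condition in (4.5), $\eta$ may be replaced by $\eta-\bar\eta$ in the second. Substituting (4.2), we find that (4.5) is equivalent to
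$$\int_1^{3/2}mf\,dS=0,\qquad\int_1^{3/2}\widetilde m\,g\,dS=0.\tag{4.6}$$

Set $g_0(S)=S^{-5/2}\omega(S)^2$ if $\theta\ge0$, and $g_0(S)=S^{-2}$ if $\theta<0$. The next lemma is proved in Appendix A.

**Lemma 4.1.** *(i) The function $m$ is nonincreasing. The function $\widetilde m$ is affine on $[1,4/3]$, with $\widetilde m(1)=1$. On $[1,3/2]$ we have $|\widetilde m-Sm|\le0.002\,Sm$.*

*(ii) We have $\int_Im\ge0.046$ and $\int_x^{3/2}m\le0.767(\frac32-x)m(x)$.*

*(iii) There are $q_1>0$ and $S_1\in(1,4/3]$ such that $j=6-4S-q_1\widetilde m$ is positive on $[1,S_1)$, nonpositive on $[S_1,3/2]$, and satisfies $\int_1^{3/2}jg_0\ge0$.*

### 4.2. The derivative of the cost

**Proposition 4.2.** *There exist $0\le a\le b<1$ for which (4.5) holds. Moreover:*

*(i) On $(0,h)$, $g$ is positive and $s^2g$ is nonincreasing. If $\theta\ge0$, so is $s^{5/2}g$. The quotient $g/g_0$ is nonincreasing on $[1,h)$.*

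*(ii) On $(h,3/2]$, $g$ is negative, and*
$$|g(S)|\le\varrho\,|g(s)|,\qquad\varrho=\Big(\frac sS\Big)^3\,\frac{2.3-S}{2.3-s},\qquad h<S\le s\le\tfrac32.$$

*Proof.* **Step 1: choice of $a,b$.** Put
$$n=\tfrac32+\eta,\qquad\mu=m\omega S^{-3/2},\qquad J(x)=\int_x^{3/2}\mu,\qquad\widetilde m=(1+\varepsilon)Sm.$$
Since $\omega S^{-3/2}$ decreases, Lemma 4.1 gives $J(x)\le0.767(\frac32-x)\mu(x)$.

The first condition in (4.6) is $\int\mu\Lambda=0$. Given this, the second becomes $\int\nu\Lambda'=0$, where
$$\nu(x)=(1+\varepsilon)x\mu(x)-\int_x^{3/2}\mu\,\big((1+\varepsilon)n-\bar n\big)$$
and $\bar n$ is the $\mu$-mean of $(1+\varepsilon)n$. The oscillation of $(1+\varepsilon)n$ on $[1,3/2]$ is at most $\frac18\log\frac32+0.008<0.059$. Hence $|\nu-x\mu|\le0.025\,x\mu$.

As $\Lambda'=(\mathbf 1_{s>h}-b)W'$, the condition $\int\nu\Lambda'=0$ determines $b\in(0,1)$. The condition $\int\mu\Lambda=0$ then determines $\Lambda(h)=(a-b)W(h)<0$, through
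$$|\Lambda(h)|\,J(1)=b\int_1^h\mu\,(W(h)-W)+(1-b)\int_h^{3/2}JW'.$$
The first term is at most $b(h-1)W'(h)J(1)$. Since $(1-b)\int_h^{3/2}\nu W'=b\int_1^h\nu W'$, the second is at most
$$\frac{0.767(\frac32-h)}{0.975\,h}\cdot1.025\,b\,hW'(h)J(1).$$
Therefore
$$|\Lambda(h)|\le z_0\,b\,hW'(h),\qquad z_0=0.19+0.215/h\le0.405.$$
By (2.1), the function $\Lambda+z_0bsW'$ decreases on $(0,h]$, so it is nonnegative there. Letting $s\to0$ gives $a\ge0$.

**Step 2: the logarithmic derivative.** Differentiating with the help of (2.1), we obtain for $s\ne h$
$$g=\omega s^{-5/2}(n\Lambda-s\Lambda'),\qquad\kappa:=-\frac{sg'}g=\frac52+3\eta-\frac{4\eta\Lambda}{n\Lambda-s\Lambda'}.$$
Let $\overline W$ be the $\mu$-mean of $W$ on $[1,3/2]$. The function $\Lambda+bW$ is minimal on $(0,h]$, and $\Lambda-(1-b)W$ is minimal on $[h,3/2]$. Comparing each with its $\mu$-mean gives
$$\Lambda\le b(\overline W-W)\ \text{ on }(0,h],\qquad\Lambda\le(1-b)(W-\overline W)\ \text{ on }[h,\tfrac32].\tag{4.7}$$

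**Step 3: proof of (i).** Put $z=\Lambda/(bsW')\ge-z_0$. Then $1+nz>0$, so $g>0$, and
$$\kappa=\tfrac52+3\eta-4\eta z/(1+nz).$$

If $\theta\ge0$, then $z/(1+nz)\le\frac23$, so $\kappa\ge\frac52$. Since $\mu$ is nonincreasing, $\overline W-W(1)\le\frac14W'(\frac32)\le0.31\,W'(1)$. By (4.7), $z\le0.31$ on $[1,h)$, and therefore $\kappa\ge\frac52+2\eta=-sg_0'/g_0$ there.

If $\theta<0$, we use $hz_0/(1-\frac32z_0)\le1.04$. This is a convex quadratic inequality in $h$, and it holds at $h=1$ and $h=3/2$. As $|\eta|\le0.056h$, we get
$$\kappa\ge\tfrac52-0.056\,(4.5+4.16)>2.$$

**Step 4: proof of (ii).** The function $S^2\mu$ is nondecreasing on $[1,4/3]$. So the $\mu$-mean of $S$ is at least $4\log\frac43>1.15$. By (4.7) and the convexity of $W$,
$$z:=\frac{\Lambda}{(1-b)sW'}\le1-\frac{1.15}s.$$
Thus $1-nz>0$, $g<0$, and $\kappa=\frac52+\eta\big(3+\frac{4z}{1-nz}\big)$. The last bracket is positive since $n>\frac43$, and it increases with $z$ and with $n\le2$. Using $\eta\le\frac12$, we obtain $\kappa\le3+s/(2.3-s)$. Integration gives (ii). ∎

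The following *sign rule* is a consequence. Let $j$ change sign once on $[1,s]\subset[1,3/2]$, from positive to nonpositive, at a point $S_1<h$. Then $jg\ge(g/g_0)(S_1)\,jg_0$ pointwise, so
$$\int_1^sjg_0\ge0\quad\Longrightarrow\quad\int_1^sjg\ge0.\tag{4.8}$$
The same holds with $S^{-2}$ in place of $g_0$, for every $\theta$.

## 5. Estimates on the averaged costs

Below, a superscript $*$ denotes the value at $s=3/2$, and $\bar B(s)=\int B(s_t)\,dt$.

### 5.1. Monotonicity

**Lemma 5.1.** *On $(0,3/2]$ we have $-\psi_1'\ge\psi_1/6\ge0$, and $B$ is nonnegative and nonincreasing. Furthermore,*
$$0\le F\max\nolimits_I\omega\le0.42\,\bar B^*.\tag{5.1}$$

*Proof.* We first show that $\psi_1^*=\int_1^{3/2}(6-4S)g\,dS$ is nonnegative. Take $j$ and $S_1$ from Lemma 4.1(iii). If $h>S_1$, then $\psi_1^*=\int jg\ge0$ by (4.6) and (4.8).

If $h\le S_1$, let $q_h$ be the value of $(6-4S)/\widetilde m$ at $h$. This quotient is at least $q_h$ to the left of $h$, and at most $q_h$ to the right. Since $g$ changes sign at $h$, we get $\psi_1^*\ge q_h\int\widetilde mg=0$.

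For $s>1$, (4.2) and (4.4) give
$$(s-1)\big(-\psi_1'-\tfrac16\psi_1\big)=\int j_s\,g\,du,\qquad j_s=1-2u-\tfrac16(s-1)(1-u).$$
An integration by parts shows that $\int j_sS^{-2}du\ge(s-1)(\frac8{81}-\frac1{12})>0$. If the zero of $j_s$ lies to the left of $S=h$, the sign rule gives $\int j_sg\ge0$. Otherwise, since $j_s/(1-u)$ decreases, $\int j_sg$ is at least $\psi_1$ times the value of this quotient at $S=h$, which lies in $[0,1]$.

In both cases $-\psi_1'\ge k(s)\psi_1$ with a bounded coefficient $k\ge\frac16$. Gronwall's lemma, applied backwards from $3/2$, yields $\psi_1\ge0$ and then $-\psi_1'\ge\psi_1/6$.

For $s\le1$, the function $g(S)$ is nondecreasing in $u$ and $-g'\ge2g$. Hence $-\psi_1'\ge2\int u(1-u)g\,du\ge\frac23\psi_1>0$.

Since $\omega'/\omega\le0.056$, the function $B$ is nonincreasing. Finally, $\Psi_2^*=0$ and Chebyshev's integral inequality give
$$F\int\omega(x_t)\,dt=\int(x_t-1)B(x_t)\,dt\in\big[0,\tfrac7{18}\bar B^*\big],$$
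which implies (5.1). ∎

**Lemma 5.2.** *The function $\chi=A'-\frac23B$ is nondecreasing on $(0,3/2]$. On this interval, $\psi_2'\le0$ and $\frac32\Psi_2'\le\psi_2$.*

*Proof.* By (2.1),
$$Q:=\frac{3\chi'}{2\omega}=\tfrac32\Psi_1''-\psi_1'+\frac\eta s(\psi_1-3\Psi_1')+\frac{9\eta^2}{2s^2}\Psi_1.$$
Since $F\ge0$, we have $\Psi_1\ge-(s-1)_+\psi_1$.

**(i)** Let $s<h$. Then $\Psi_1'\le0\le\Psi_1''$, and
$$\tfrac32\Psi_1''-\psi_1'=\int(u+\tfrac12u^2)(-g')\,du\ge\max\big(\tfrac43|\Psi_1'|,\tfrac16\psi_1\big)\ge\tfrac23|\Psi_1'|+\tfrac1{12}\psi_1.$$
The remaining terms of $Q$ have a nonnegative sum if $\theta\ge0$. If $\theta<0$, their sum is at least $-0.17|\Psi_1'|-0.07\psi_1$. Thus $Q\ge0$.

**(ii)** Let $s>h$, and put $d=s-1$ and $\zeta=\eta d/s\in[-0.028,\frac16]$. By (4.2) and (4.4),
$$d\,\Psi_1''=|g(s)|+2\int ug\,du,\qquad-d\,\psi_1'=\int(1-2u)g\,du.$$
Consequently
$$d\,Q\ge\tfrac32|g(s)|+\int(U_0+U_1u)\,g\,du,\qquad U_0=1+\zeta-\tfrac92\zeta^2,\quad U_1=1+2\zeta+\tfrac92\zeta^2.$$
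Here $0<U_0\le\frac{19}{18}$ and $U_1\ge0.94$. We also have $U_1-0.992\,U_0d\le1.01$. This is clear if $\zeta\le0$. If $\zeta\ge0$, it follows from $U_0\ge1$ and from $\zeta\le d/(2s)$, which gives $U_1\le1.001+d$.

By (4.6), $\int_1^s\widetilde mg\ge0$, so we may subtract $U_0\widetilde m$ from the weight $U_0+U_1u$. Lemma 4.1(i) gives
$$1+0.992(S-1)-S(1-m)\le\widetilde m\le1+1.008(S-1).$$
It follows that
$$0\le U_0+U_1u-U_0\widetilde m\le1.01\,u+\tfrac{19}{18}S(1-m).$$
We discard the positive part of $g$ and use Proposition 4.2(ii):
$$d\,Q\ge|g(s)|\Big[\tfrac32-1.01\int u\varrho\,du-\tfrac{19}{18}\int S(1-m)\varrho\,du\Big].$$

For fixed $u$, both $S$ and $\varrho$ increase with $s$. Evaluating at $s=3/2$, we find
$$\int u\varrho\,du\le\tfrac{135}8\big(\tfrac{83}{180}-\log\tfrac32\big)<0.94,\qquad\int_{S\ge4/3}S\varrho\,du\le\tfrac{135}{16}\big(\tfrac{23}{120}-\log\tfrac98\big)<0.624.$$
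The function $1-m$ vanishes for $S\le4/3$ and is nondecreasing. Its mean on $[4/3,s]$ is at most $1-6\cdot0.046=0.724$. Since $S\varrho$ decreases in $S$, Chebyshev's inequality shows that the bracket exceeds $1.5-0.95-0.48>0$.

**(iii)** We now know that $-B'+kA''\ge0$ for $k=0$ and $k=\frac32$, hence for all $k\in[0,\frac32]$. By (4.3),
$$-\psi_2'=\int t^2\big[-B'+\tfrac43(1-t^2)A''\big](s_t)\,dt\ge0,\qquad\tfrac32\Psi_2''-\psi_2'=\int t^2\big[-B'+x_tA''\big](s_t)\,dt\ge0.$$
As $\frac32\Psi_2'-\psi_2$ vanishes at $3/2$, the proof is complete. ∎

### 5.2. Values at the endpoint

**Lemma 5.3.** *We have $A^*=\frac29\psi_2^*$, $\ \psi_2^*\ge\frac25B^*$, and $f^*\ge1.3A^*+\frac13B^*$.*

*Proof.* The identity follows from (4.4) and (4.5). In the rest of the proof, integrands are evaluated at $x_t$. By (4.5),
$$\int x_t\chi\,dt=\tfrac19\int(1-t^2)B\,dt\ge\tfrac2{27}\bar B^*,\qquad\psi_2^*=\tfrac32\int t^2\chi\,dt+\int t^2B\,dt.$$
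The functions $\chi$, $t^2/x_t$ and $t^4/x_t$ are nondecreasing, and $\int x_t\,dt=\frac{25}{18}$. Hence
$$\chi^*\ge\tfrac4{75}\bar B^*,\qquad\int t^2\chi\,dt\ge\tfrac4{225}\bar B^*,\qquad\int t^4\chi\,dt\ge0.$$

From $A=F\omega-(s-1)B$ we get $(s-1)|B'|=\chi+\frac53B-F\omega'$. On $I$, (5.1) gives $F\omega'\le0.024\bar B^*$. Since $|B'|\ge2(s-1)|B'|$,
$$\int t^2B\,dt=\tfrac13B^*+\tfrac19\int t^4|B'|\,dt\ge\tfrac{11}{27}B^*-0.002\,\bar B^*.$$
Thus $\psi_2^*\ge\frac{11}{27}B^*\ge\frac25B^*$.

In the other direction, $\psi_2^*\le\frac12\chi^*+\frac13\bar B^*\le\frac{27}4\chi^*$, that is, $\chi^*\ge\frac23A^*$. By (4.4),
$$f^*=\big(1+\tfrac13\eta^*\big)A^*+\tfrac13B^*+\tfrac12\chi^*.$$
Since $\eta^*\ge-0.084$, the last claim follows. ∎

### 5.3. Estimates needed for obtuse triangles

For $s\le3/2$, put $C=\frac32B+2\Psi_2'$ and $P=\psi_2-3B$. Define
$$D(v,s)=G_1(v,s)-\Psi_1(s)-(1-v)\psi_1(s)\quad\text{for }v\le1,\qquad D(v,s)=0\quad\text{for }v\ge1.$$

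**Lemma 5.4.** *(i) We have $C\ge0$ on $(0,3/2]$, and $eC\ge P/8$ on $I$.*

*(ii) The function $D$ is nonnegative and nonincreasing in $v$. For $s\in I$ and all $v>0$,*
$$\omega(s)D(v,s)\ge P(s)_+\big(\tfrac78-\tfrac43v\big).$$

*Proof.* (i) By (4.4), $eC=\frac32eB+A-\Psi_2$.

Let $s<4/3$ and $x\in[s,4/3]$. By (5.1), $F\le0.42\,\psi_1(s)$, and by (2.1), $\omega(x)\ge\frac34s\,\omega(s)$. Hence
$$A(s)-A(x)=F\big(\omega(s)-\omega(x)\big)+(x-1)B(x)-(s-1)B(s)\le1.32\,|e|\,B(s).$$
Averaging over $x=s_t$ gives $eC\le0$, so $C\ge0$.

Now let $s\in I$, and write $B=B(s)$ and $\bar B=\bar B(s)\ge B$. By (5.1), $F|\omega'|\le0.16\bar B$ throughout $I$. Using $A=F\omega-(s-1)B$ and $A'\ge F\omega'-B$ in (4.3), we obtain
$$eC\ge\tfrac13(\bar B-B)+\tfrac56eB-0.11\,e\bar B,\qquad\psi_2\le\big(\tfrac73+\tfrac89\cdot0.16\big)\bar B\le2.48\,\bar B.$$
Since $e\le\frac16$, these imply $C\ge0$ (by continuity at $e=0$) and
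$$8eC-P\ge(\tfrac83-0.15-2.48)\bar B\ge0.$$

(ii) For $s\le1$, the first assertion follows from the convexity of $f$ on $(0,1]$. For $s>1$ and $x=1-v\in[0,1)$, (4.2) gives
$$D=\frac{x^2}{s-1+x}\Big(\int_0^1(1-u)\,g(1-ux)\,du-\psi_1(s)\Big).$$
The integral is nondecreasing in $x$. By Proposition 4.2(i), it is at least $g(1)(\frac12+\frac x3+\frac{x^2}4)$, whereas $\psi_1\le g(1)/2$. This proves the first assertion.

Let $s\in I$. We claim that $\psi_2(s)\le0.73\,\omega(s)g(1)$. Indeed,
$$\psi_2(s)\le\psi_2(\tfrac43)=\omega(\tfrac43)\Big[\int_1^{4/3}(4-S)g\,dS+\tfrac23(\eta\Psi_1)(\tfrac43)\Big],$$
and (4.2), (5.1) give $-\frac16g(1)\le\Psi_1(\frac43)\le0.044\,g(1)$. There are two cases.

- If $\theta\ge0$, then $g\le g(1)S^{-5/2}$. The bracket is at most $(\frac23+0.015)g(1)$, and $\omega(\frac43)\le1.061\,\omega(s)$.
- If $\theta<0$, then $g\le g(1)S^{-2}$. The bracket is at most $(1-\log\frac43+0.009)g(1)$, and $\omega(\frac43)\le\omega(s)$.

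The claim follows in both cases.

Only $x\ge\frac{11}{32}$ needs to be considered. Since $\frac12+\frac x3+\frac{x^2}4\ge0.71(\frac12+x)$, we have for such $x$
$$\omega D\ge x^2\big(0.71\,\omega g(1)-2B\big)\ge\tfrac{32}{33}Px^2.$$
Finally, $\frac{32}{33}x^2\ge\frac43(x-\frac{11}{32})=\frac78-\frac43v$. ∎

## 6. Construction of the test functions

**Proposition 6.1.** *With $a,b$ as in Proposition 4.2, there exist functions $\gamma_1,\gamma_2$ satisfying the hypotheses of Proposition 3.5.*

*Proof.* **(i) The range $s\le3/2$.** With $w=1-v$, set
$$\gamma_1=\Psi_1+w\psi_1+D,\qquad\gamma_2=\Psi_2+w\psi_2.$$
By Lemmas 5.2 and 5.3, $\psi_2\ge\psi_2^*\ge0$. The function $\gamma_2(\frac23s,s)$ vanishes at $3/2$. Its derivative is $\Psi_2'-\frac23\psi_2+(1-\frac23s)\psi_2'\le0$. This gives (T3).

For $v\le1$ we have $\gamma_1=G_1$, and (T1) is an equality. For $v>1$, (4.4) shows that the left side of (T1) equals $f+w^2\psi_1'\le f$.

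For (T2), put $\delta=R^2-\frac43\le e$. Lemma 3.4(i) gives
$$\delta+\tfrac43w\ge0,\qquad\sum\lambda_i(1-v_i)=3w+\tfrac32\delta.$$
By (4.4), the right side of (T2) minus its left side is $E+\omega\sum\lambda_iD(v_i,s)$, where
$$E=\big(\delta+\tfrac43w\big)C+2\delta w\,\psi_2'.$$
The sum involving $D$ is nonnegative by Lemma 3.4(ii). The numbers $\delta$ and $w$ cannot both be negative, so $E\ge0$ unless both are positive.

Suppose both are positive. The expression $E$ is affine in $\delta\in[0,e]$, is nonnegative at $\delta=0$, and equals $eC-wP$ at $\delta=e$. By Lemma 5.4(i),
$$E\ge-P_+(\tfrac78-v)_+.$$
If $v<\frac78$, then $v<\frac23R^2$ because $R^2>\frac43$. Lemmas 3.4(ii) and 5.4(ii) then give $\omega\sum\lambda_iD(v_i,s)\ge P_+(\frac78-v)$. This proves (T2).

**(ii) Definition for $s>3/2$.** Put $\rho=3/(2s)$ and, from now on, $w=1-\rho v$. Define
$$\alpha_1=B^*\rho^4,\qquad\alpha_2=\tfrac35\alpha_1+\big(\psi_2^*-\tfrac35B^*\big)\rho^{23/2},\qquad\beta=\tfrac29\max\big(\alpha_2,\psi_2^*\rho^4\big),$$
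$$\gamma_1=\frac{\beta+\alpha_1w}{\omega}+\widehat D,\qquad\gamma_2=\alpha_2w,\qquad\widehat D=D(v,\tfrac32)\,\frac{\frac32-v}{s-v},$$
with $\widehat D=0$ for $v\ge1$. These functions agree at $s=3/2$ with those of step (i), and (T3) is an equality.

The quotient $\alpha_2/\rho^4$ lies between $\psi_2^*$ and $\frac35B^*$. By Lemma 5.3 and direct computation,
$$\alpha_2\ge\tfrac25\alpha_1\ge0,\qquad\alpha_1\le\tfrac{45}4\beta,\qquad s\alpha_2'=\tfrac92\alpha_1-\tfrac{23}2\alpha_2\le0,\qquad\alpha_2-3\alpha_1\le P^*\rho^{23/2}.\tag{6.1}$$
Either $\beta=A^*\rho^4$ for all $s$, or $\beta=\frac29\alpha_2$ for all $s$. In the second case $s\beta'=\alpha_1-\frac{23}2\beta$. In both cases (6.1) shows that $s\beta'\le-\beta/4$, and that $L=1.3\beta+\frac13\alpha_1$ satisfies $sL'\le-\frac52L$. By Lemma 5.3,
$$L\le f^*\rho^{5/2}.\tag{6.2}$$

**(iii) Verification of (T1) for $s>3/2$.** The operator $1+(s-v)\partial_s$ annihilates $\widehat D$. We have $s\,\partial_sw=1-w$ and $(s-v)/s=(1+2w)/3\in[0,1]$. So $\omega$ times the left side of (T1) equals
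$$\beta+\frac{1+2w}3\,(s\beta'+\eta\beta)+\frac{\alpha_1}3\big(1+\eta w-(10-2\eta)w^2\big).$$
The first two terms sum to at most $\frac54\beta$.

The last parenthesis is at most $1+\eta^2/(40-8\eta)$. For $|\eta|\le\frac12$ this is less than $1.01$. For $\eta<-\frac12$ it is less than $\omega^2=(1-2\eta)/(1-\frac32\theta)$.

By (6.1), the whole expression is therefore at most $L\max(1,\omega^2)$. Now use (6.2), the inequality $\omega^2\ge\rho$, and the fact that $\Lambda$ increases beyond $h$:
$$L\max(1,\omega^2)\le\omega^2\rho^{3/2}f^*\le\omega f.$$

**(iv) Verification of (T2) for $s>3/2$.** Put $\delta=\rho R^2-\frac43\le\frac16$. Again $\delta+\frac43w\ge0$. By Lemma 3.4(i) and (6.1), the right side of (T2) minus its left side is $E+\omega\sum\lambda_i\widehat D(v_i,s)$, where
$$E=\beta-\tfrac29\alpha_2+\big(\delta+\tfrac43w\big)\big(\tfrac32\alpha_1+\tfrac43\alpha_2\big)-\tfrac43\delta w\,(\alpha_2-s\alpha_2').$$
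The function $\widehat D$ is nonnegative and nonincreasing in $v$. As in step (i), only the case $\delta,w>0$ requires an argument, and then $R^2>\frac43$.

In this case $E\ge0$ at $\delta=0$, while at $\delta=\frac16$
$$E=\beta+\tfrac14\alpha_1-(\alpha_2-3\alpha_1)w\ge-P^*_+\,\rho^4\big[\rho^{15/2}(1-\rho v)-\tfrac29\big].$$
For $v_0=\min(v,\frac79)$, the function $\rho^{15/2}(1-\rho v_0)$ increases on $(0,1]$. So the bracket is at most $(\frac79-v)_+$. As $E$ is affine in $\delta$,
$$E\ge-P_+^*\rho^4(\tfrac79-v)_+.$$

On the other hand, for $v\le1$,
$$\omega\,\frac{\frac32-v}{s-v}\ge\frac{\rho^{3/2}}{3-2\rho}\ge\rho^4.$$
Lemma 5.4(ii) thus gives $\omega\widehat D(x,s)\ge P_+^*\rho^4(\frac78-\frac43x)$ for all $x$. Lemma 3.4(ii) completes the proof. ∎

## 7. Statement and proof of the main result

**Theorem 7.1.** *Let $\mathcal B$ be an arrangement of type (H), (C) or (S), and let $T$ be a comparison tetrahedron. In case (S), assume that $T$ has edge length at most $\pi/5$. If $\operatorname{dens}(\mathcal B)\le\operatorname{dens}(T)$, then*
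$$\operatorname{cov}(\mathcal B)\le\operatorname{cov}(T).$$

*Proof.* **(i)** We may assume $1<h<3/2$. Choose $a,b$ by Proposition 4.2. Propositions 3.5 and 6.1 give
$$|U|+aV\ge b|M|,\tag{7.1}$$
provided that, in case (S), the centres lie in no closed hemisphere.

**(ii)** Suppose that the centres do lie in a closed hemisphere. Add a ball centred at the pole of the opposite hemisphere. Since $\sin^2r=\ell^2h<\frac12$, it is disjoint from the other balls. As $a<1$, the left side of (7.1) decreases.

Each new centre is at distance at least $\pi/2$ from all earlier ones, so this can be repeated only finitely often. Hence (7.1) holds for the original arrangement too.

**(iii)** Apply Remark 3.3 to $T$, with the test functions $\Psi_1$ and $\Psi_2$. All edges and faces of $T$ have $v=1$. By (4.4), $\mathcal I_1[f/\omega]$ is a multiple of $\Psi_2(3/2)=0$. Formula (3.2) for $T$ therefore reads
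$$1-\operatorname{cov}(T)+a\operatorname{dens}(T)=b.$$
Together with (7.1), this gives
$$\operatorname{cov}(\mathcal B)-\operatorname{cov}(T)\le a\big(\operatorname{dens}(\mathcal B)-\operatorname{dens}(T)\big)\le0.\qquad∎$$

Let $\Omega_T$ be the solid angle at a vertex of a compact regular tetrahedron $T$. The two densities agree for every $r$ exactly when
$$\frac{\Omega_T}{\pi|T|}=\frac N{|M|}.\tag{7.2}$$
In $\mathbb H^3$, the left side takes every positive value. In $\mathbb S^3$, it equals $120/|\mathbb S^3|$ for the cell of the 600-cell, whose edge length is $\pi/5$, and it tends to infinity as $T$ shrinks. So an admissible $T$ satisfying (7.2) exists in case (H) for every $N$, and in case (S) for every $N\ge120$.

**Corollary 7.2 (moment theorem).** *Let $X$ be a set of $N$ points in a closed hyperbolic three-manifold $M$, or of $N\ge120$ points in $M=\mathbb S^3$. Let $T$ be as above, with vertex set $X_T$. Then, for every nondecreasing function $\varphi:[0,\infty)\to\mathbb R$,*
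$$\frac1{|M|}\int_M\varphi\big(\operatorname{dist}(x,X)\big)\,dx\ \ge\ \frac1{|T|}\int_T\varphi\big(\operatorname{dist}(x,X_T)\big)\,dx.$$

*Proof.* Theorem 7.1 compares the distribution functions of the two distances at every $r$. ∎

For horoballs the bound cannot be improved. Let $v_3=1.01494\ldots$ be the volume of the regular ideal tetrahedron, and put $d_\infty=\sqrt3/(2v_3)=0.85327\ldots$.

**Corollary 7.3.** *Among all arrangements of type (C) with a given density, the covered fraction is maximal for the complement of the figure-eight knot. For density $d_\infty h$ with $1\le h\le\frac43$, the maximum equals*
$$d_\infty h-\frac\pi{v_3}\,(h-1-\log h).$$
*In particular, horoballs of total volume $|M|$ leave more than $4.1\%$ of $M$ uncovered.*

*Proof.* The figure-eight knot complement consists of two regular ideal tetrahedra, and the lifts of its cusp are placed symmetrically at their vertices. So it gives equality in Theorem 7.1.

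For the formula, use the upper half-space model. Place one vertex of $T$ at infinity and the others at the vertices of a unit equilateral triangle. The horoball at infinity is $\{z\ge h^{-1/2}\}$, and it has volume $\sqrt3\,h/8$ over the triangle.

The bisectors with the other three horoballs are unit hemispheres. For $h\le4/3$, they cut off disjoint pieces of total volume
$$\frac\pi2\int_{h^{-1/2}}^1(1-z^2)z^{-3}\,dz=\frac\pi4(h-1-\log h).$$
Sum over the four vertices and divide by $v_3$. Density one corresponds to $h=1.1719\ldots$, for which the uncovered fraction is $0.0411\ldots$. ∎

## 8. On the scope of the result and possible generalizations

- Equality in Theorem 7.1 holds whenever the centres are the vertices of a tiling by copies of $T$. Besides the ideal tessellation used above, this happens for the 600-cell. We do not claim sharpness in other cases.
- The estimates of Sections 4–6 include the value $\theta=0$. With $c=1$ and $Y=x-o_\sigma$, the same proof therefore applies to flat tori.
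- On $\mathbb S^3$, the restriction $N\ge120$ enters through the bound $\theta\ge-0.112$, above all in Proposition 4.2(i). We have not optimized it. We do not prove (1.1) for $5\le N<120$.
- Proposition 3.1 has an analogue in every dimension. Lemma 3.4(ii) and the sign of $\psi_1^*$ use the low dimension, and we have no counterpart of Proposition 6.1 in dimension four or higher.

## Appendix A: Proof of Lemma 4.1

**The flat kernel.** Let $\phi_0=\arctan(1/\sqrt2)=0.615479\ldots$. For $\theta=0$, the normalizing constant is $Z_0=3\sqrt2\,\phi_0$, and the kernel $m$ becomes
$$m_0(S)=1-\phi_0^{-1}\arctan\sqrt{(3S-4)_+}.$$
In the interior of $I$ we have $-m_0'=\big(2\phi_0(S-1)\sqrt{3S-4}\big)^{-1}$, so $m_0''\ge5|m_0'|$.

The function $Z_0m_0$ is the probability density of $1+\xi$, where $\xi=u(2+t^2)/6$ with $u,t$ independent and uniform on $[0,1]$. To six decimals, the first four moments of $\xi$ are
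$$0.194444,\qquad0.051235,\qquad0.015443,\qquad0.005049.$$
Direct integration over $[1,3/2]$ gives
$$\int m_0=Z_0^{-1}=0.382957\ldots,\qquad\int m_0S^{-3/2}=2-\frac\pi{3\phi_0}=0.29856\ldots.$$
We also use the Taylor bounds
$$(1+\xi)^{-1}\le1-\xi+\xi^2-\xi^3+\xi^4,\qquad(1+\xi)^{-1/2}\ge1-\tfrac12\xi+\tfrac38\xi^2-\tfrac5{16}\xi^3.$$
They yield
$$\int m_0S^{-1}\le0.32414,\qquad\int m_0S^{-1/2}\ge1.1763\int m_0S^{-3/2}.\tag{A.1}$$

Write $\bar\omega=Z/Z_0$. The quotient $\bar\omega m(S)/m_0(S)$ is the mean of $\omega(x_t)$ over $\{x_t>S\}$ with respect to $dt/(x_t-1)$.

**Proof of (i).** The monotonicity of $m$ and the affinity of $\widetilde m$ are clear. The identity $\widetilde m(1)=1$ is the definition of $\bar\eta$.

For $S\in I$ and $x_t>S$,
$$|\eta(x_t)-\bar\eta|\,(x_t-S)\le\tfrac1{48}\log\tfrac98\le0.002\,S.$$
This proves the estimate on $I$. It extends to $[1,4/3]$ by affinity.

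**Proof of (ii).** The integral $\int_Im$ is the mean of $t^2/6$ with respect to $\omega(x_t)\,dt/(x_t-1)$. For $\theta=0$ it equals $0.04962\ldots$. For $\theta>0$ it is smaller, by a factor of at most $1.061$. For $\theta<0$ it is larger, by a factor of at most $1.0093$. Hence $0.046\le\int_Im\le0.0501$.

The upper bound gives the second claim for $x\le4/3$. On $I$, the function $m_0$ is convex and $m/m_0$ varies by a factor of at most $1.061$. So the claim holds there with the constant $0.54$.

**Proof of (iii).** Let $q_0=\frac{4\sqrt2}3\phi_0=1.1605\ldots$. On $I$, the function $Sm_0$ is convex, and so is $S\omega m_0$ when $\theta<0$. Both vanish at $3/2$ with slope $-4/q_0$. Moreover, $\bar\omega m\ge m_0$ if $\theta\ge0$, and $\bar\omega m\ge\omega m_0$ on $I$ if $\theta<0$. Therefore $6-4S\le q_0\bar\omega Sm$ on $I$.

Take $q_1=q_0\bar\omega/0.998$. Then $j$ is nonpositive on $I$, affine on $[1,4/3]$, and positive at $1$. This defines $S_1$. By (i),
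$$j\ge6-4S-1.1653\,\bar\omega Sm.$$

If $\theta<0$, then $\bar\omega m\le m_0$, and (A.1) gives
$$\int jS^{-2}\ge2-4\log\tfrac32-1.1653\cdot0.32414>0.$$

If $\theta\ge0$, then $\bar\omega m\le\bar\omega m_0$ and $S_1\le6/(4+q_0)<1.17$. By convexity, $\omega(x_t)\le1+0.091\,\theta(1-t^2)$. The mean of $1-t^2$ with respect to $dt/(x_t-1)$ is less than $0.703$, so $\bar\omega\le1+0.064\,\theta$. Next,
$$\omega^2(S)-\omega^2(S_1)=\theta(S_1-S)\,\omega^2(S)\,\omega^2(S_1),\qquad\omega\ge1,\qquad(S_1-S)j\ge0.$$
Consequently
$$\int jg_0\ge\omega^2(S_1)\int jS^{-5/2}\big(1+\theta(S_1-S)\big)\,dS.$$
We have
$$\int(6-4S)S^{-5/2}=\tfrac{16}3\sqrt{\tfrac23}-4>0.35464,\qquad\int(6-4S)S^{-3/2}=20-8\sqrt6.$$
The ratio of the second integral to the first is less than $1.1394$. Put $y=1+\theta(S_1-1.1763)\in(0,1]$. By (A.1),
$$\int jS^{-5/2}\big(1+\theta(S_1-S)\big)\,dS\ \ge\ 0.35464\,(y+0.0369\,\theta)-0.34793\,(1+0.064\,\theta)\,y\ \ge\ y\,(0.0067-0.0092\,\theta).$$
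This is positive because $\theta\le2/3$. ∎
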